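\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.1in,vmargin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ptor}{\mathcal{PI}}
\newcommand{\pia}{\Pi\mathrm{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}

\title{Finiteness properties of the palindromic Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{palindromic Torelli group} $\ptor_n$ consists of the automorphisms of the free group $F_n$ that send each basis element to a palindrome and act trivially on the abelianisation. Fullarton found an infinite generating set for it. We prove that $\ptor_n$ is finitely presented for $n\geq 1469$, and that for every $m$ it is of type $\mathrm F_m$ once $n$ exceeds an explicit bound. We also prove that $\ptor_n$ is not of type $\mathrm{FP}_{n-2}$ for any $n\geq3$.
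\end{abstract}

\section{Introduction}

Fix a free basis $X=\{x_1,\dots,x_n\}$ of $F_n$. Collins \cite{Co} introduced the group $\pia_n$ of automorphisms sending every $x_i$ to a palindrome. The kernel of its action on $H=H_1(F_n;\Z)$ is the palindromic Torelli group $\ptor_n$. Fullarton \cite{Fu} proved that, for $n\geq3$, this kernel is generated by two infinite families, the doubled commutator transvections and the separating $\pi$-twists.

We show that in large rank finitely many of these generators and finitely many relations suffice, and that the analogous statement holds in every degree. A group is \emph{of type $\mathrm F_m$} if it has a classifying space with finite $m$-skeleton. Thus $\mathrm F_1$ means finitely generated and $\mathrm F_2$ means finitely presented. Put
\[
\rho_0=3,\qquad \rho_{m+1}=(4m+9)(\rho_m+6m+8).
\]
Then $\rho_2=1469$, and $\rho_m\leq 5\cdot4^m(m+2)!$ for all $m$.

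\begin{maintheorem}\label{A}
For every $m\geq0$ and every $n\geq\rho_m$, the group $\ptor_n$ is of type $\mathrm F_m$.
\end{maintheorem}

Combining the case $m=2$ with Fullarton's theorem gives the following.

\begin{corollary}
For $n\geq1469$, the group $\ptor_n$ has a finite presentation whose generators are doubled commutator transvections and separating $\pi$-twists.
\end{corollary}

The rank has to grow with $m$. Jensen--McCammond--Meier \cite[Corollary 6.3]{JMM} showed that $\ptor_n$ is not of finite homological type for $n\geq3$. We show that finiteness fails by degree $n-2$.

\begin{maintheorem}\label{B}
For $n\geq3$, we have $H_j(\ptor_n;M)=0$ for all $j\geq n-1$ and all modules $M$, and $\ptor_n$ is not of type $\mathrm{FP}_{n-2}$. In particular, $\ptor_4$ is not finitely presented.
\end{maintheorem}

The best possible statement would therefore be that $\ptor_n$ is of type $\mathrm F_{n-3}$. We have not been able to prove or disprove this. In particular, we do not decide finite presentability for $5\leq n\leq1468$.

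\textbf{A comparison with other Torelli groups.}
Gaifullin \cite{Ga} proved that the Torelli group of a genus $g$ surface has finitely generated homology in degrees at most $g-2$. We borrow his strategy of controlling one transvection at a time and then applying bounded generation. Luo--Watanabe \cite{LW} used this strategy to show that the hyperelliptic Torelli group, the surface analogue of $\ptor_n$, has finitely generated abelianisation for $g\geq3$. Our Proposition~\ref{birman} plays the role of their theorem on point-pushing coinvariants. For free groups, Ershov \cite{Er} proved finite presentability of certain groups lying strictly between $\mathrm{IA}_n$ and $\mathrm{Aut}(F_n)$. Theorem~\ref{B} is in the spirit of Bestvina--Bux--Margalit \cite{BBM}.

\textbf{Approach of the paper.}
We induct on $m$. If $\ptor_n$ is of type $\mathrm F_m$, the obstruction to type $\mathrm F_{m+1}$ is a collection of $m$-spheres, on which the congruence group $\Gamma_n[2]$ acts up to finitely generated errors. No Noetherian ring is available here, and we do not show directly that the orbit of a sphere under a transvection is killed by finitely many cells. We show instead that it can be exchanged for finitely many orbits of one fixed abelian unipotent group. Bounded generation and the centrality of $K_2$ extend this to the whole congruence group. The abelian group is then removed using its distortion.

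\textbf{Conventions.}
Functions are composed from right to left, $[a,b]=aba^{-1}b^{-1}$, and $[n]=\{1,\dots,n\}$. A space is $(-1)$-connected if it is non-empty. Maps and homotopies between spaces with group actions are equivariant; connectivity refers to the underlying spaces.

\textbf{Outline of the paper.}
Section 2 introduces the groups and a language for the induction. Section 3 proves Theorem~\ref{A}, assuming two connectivity theorems and an arithmetic criterion. These are proved in Sections 4 and 5. Section 6 proves Theorem~\ref{B}.

\section{Palindromic automorphisms and submodules of spheres}

Let $G_n\leq\pia_n$ be the pure palindromic automorphism group, and write $K_n=\ptor_n$. By \cite[Section 2]{Fu}, the quotient $G_n/K_n$ is the level 2 congruence subgroup $\Gamma_n[2]\leq\mathrm{GL}(n,\Z)$. Let $s_0$ invert every $x_i$, and put $s_i=x_is_0$ in $W=F_n\rtimes\langle s_0\rangle$. Then $W$ is the free product of the groups $\langle s_i\rangle\cong\Z/2$. The group $G_n$ consists of the automorphisms of $W$ that fix $s_0$ and send each $s_i$ to a conjugate.

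Let $e_i\in H$ be the class of $x_i$. The \emph{support} of a vector or covector is the set of indices at which it is \emph{odd}. It is unchanged by $\Gamma_n[2]$. For $v\in H$ and $\phi\in H^*$ with $\phi(v)=0$, define $t_{v,\phi}\in\Gamma_n[2]$ by $t_{v,\phi}(y)=y+2\phi(y)v$. When $\psi(v)=\phi(v)=\phi(u)=0$, we have
\begin{equation}\label{comm}
[t_{v,\psi},t_{u,\phi}]=t_{v,\phi}^{\,2\psi(u)}.
\end{equation}

\textbf{The groups $K(R,T)$.}
For $R\subset[n]$, let $F_R$ and $H_R$ be generated by the $x_i$ and $e_i$ with $i\in R$, and let $W_R=F_R\rtimes\langle s_0\rangle$. For $T$ disjoint from $R$, let $G(R,T)\leq G_n$ consist of the elements that preserve $F_R$, conjugate each $s_i$ with $i\in T$ by an element of $W_R$, and fix the $s_i$ with $i\notin R\cup T$. Put $K(R,T)=G(R,T)\cap K_n$, and omit $T$ when it is empty. Then
\[
G(R,T)\cong W_R^{\,T}\rtimes G(R),\qquad K(R,T)\cong[F_R,F_R]^T\rtimes K(R).
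\]
The image of $G(R,T)$ consists of all elements of $\Gamma_n[2]$ that preserve $H_R$, send $e_i$ into $\pm e_i+H_R$ for $i\in T$, and fix the $e_i$ with $i\notin R\cup T$.

\textbf{Submodules.}
Fix $m\geq0$. An \emph{$N$-complex} is a CW complex on which the group $N$ acts freely and cellularly. It is \emph{cocompact} if it has finitely many orbits of cells. The action on an \emph{$N$-space} need not be free. We write $EN$ for a contractible $N$-complex, and $\overline P$ for the result of killing the homotopy groups of $P$ above degree $m$ by attaching free cells.

Two standard facts are used throughout \cite{Wa,Ge}. First, after attaching finitely many orbits of cells to the target, a map extends over any given cocompact complex, and two maps from a cocompact complex become homotopic. Second, if $N$ is of type $\mathrm F_m$, any cocompact $N$-complex becomes $(m-1)$-connected after attaching finitely many orbits of cells of dimension at most $m$.

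Let $N$ be of type $\mathrm F_m$. A \emph{model} for $N$ is a cocompact $(m-1)$-connected $N$-complex $Y=Y_N$ of dimension at most $m$. Let $Z(N)$ be the set of all continuous maps $S^m\to Y$. For $I\subset Z(N)$, form $Y[I]$ by attaching an orbit of $(m+1)$-cells along each member of $I$. The \emph{submodule generated by $I$} is the set of spheres that are null-homotopic in $Y[I]$, and a sum of submodules is the submodule generated by their union.

For $m\geq2$ these are the $\Z N$-submodules of $\pi_m(Y)$. For $m=1$ they are the invariant normal subgroups of $\pi_1(Y)$, and for $m=0$ the invariant equivalence relations on $Y$. The \emph{kernel} of a map from $Y$ is the submodule of spheres with null-homotopic image. A submodule is \emph{small} if it lies in a finitely generated one. Thus
\[
N\text{ is of type }\mathrm F_{m+1}\iff Z(N)\text{ is small}.
\]
The letter $D$ always denotes a finitely generated submodule.

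A homomorphism $N\to N'$ induces a map $f$ of models, and so images $fI$ and preimages $f^{-1}I'$ of submodules. Maps induced by inclusions are denoted $i$. Write $f\equiv g \bmod I'$ if $f$ is homotopic in $Y_{N'}[I']$ to a translate of $g$ by an element of $N'$. This implies
\[
fI\subset gI+I',\qquad fh\equiv gh \bmod I',\qquad hf\equiv hg\bmod hI'.
\]
If the underlying homomorphisms differ by an inner automorphism, then $f\equiv g\bmod D$ for some $D$. For a split epimorphism $N\to N'$, we choose $Y_{N'}\subset Y_N$ and take the induced map $p$ to be a retraction. It is then onto on $\pi_m$, so
\begin{equation}\label{lattice}
p^{-1}(pI+I')=I+p^{-1}I'.
\end{equation}

\textbf{Smallness relative to a subgroup.}
Suppose that $N\lhd G$. For $\gamma\in G/N$, let $f_\gamma\colon Y\to Y$ be induced by conjugation by a lift of $\gamma$. Negative powers of $f_\gamma$ mean powers of $f_{\gamma^{-1}}$. Let $L\leq G/N$ have a finite symmetric generating set. Each word $w$ in the generators gives a composite $f_w$, and we put $L\cdot I=\sum_wf_wI$.

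A submodule is \emph{$L$-small} if it lies in some $L\cdot D$. Write $L\preceq L'$ if every $L$-small submodule is $L'$-small. In these notations we abbreviate $\langle t\rangle$ to $t$.

\begin{lemma}\label{formal}
\begin{enumerate}
\item Let $f$ be induced by a homomorphism of pairs $(G,N)\to(G',N')$ taking $L$ into $L'$. There is a $D$ with $f(L\cdot I)\subset L'\cdot(fI+D)$ for all $I$. Hence $L$-smallness is independent of all choices, and $f$ takes $L$-small submodules to $L'$-small ones.
\item If $t$ normalises $L$, every $\langle L,t\rangle$-small submodule lies in $L\cdot M$ for some $t$-small $M$.
\item Let $U$ be a finitely generated abelian group normalising $L$. If the $t\in U$ with $t\preceq L$ generate a subgroup of finite index, then $UL\preceq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $D$ so that, for each generator $s$ of $L$, we have $ff_s\equiv f_wf\bmod D$ for some word $w$ in $L'$. Induct on word length.

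(2) By (1), $L\cdot(t\cdot D)$ is invariant under $f_t^{\pm1}$ when $D$ is large.

(3) A $t$-small submodule lies in some $\sum_{k\in\Z}f_t^kD$, so $t\preceq t^j$ for all $j\geq1$. By (2), if $t$ normalises $L_1$ and $t^j\preceq L_1$, then $\langle L_1,t\rangle\preceq L_1$. Now adjoin generators to $L$ one at a time, starting with those of the finite index subgroup.
\end{proof}

The next lemma gives the topological meaning of $L$-smallness.

\begin{lemma}\label{top}
Suppose that $L=G/N$ is of type $\mathrm F_\infty$, and let $P$ be a cocompact $G$-complex.
\begin{enumerate}
\item The kernel of any $N$-map $Y\to P$ is $L$-small.
\item There is a cocompact $G$-complex $P'\supset P$ with an $m$-connected $N$-map $Y\to P'$.
\end{enumerate}
Conversely, every $L$-small submodule lies in a kernel as in \textup{(1)}.
\end{lemma}

\begin{proof}
For the converse, the image in $Z(G)$ of an $L$-small submodule is small, by Lemma~\ref{formal}(1).

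Using a mapping cylinder or a disjoint union, assume that $G\times_NY\subset P$. Let $\Sigma$ be a cocompact simplicial $L$-complex that is $(m+1+\dim P)$-connected. Up to homotopy equivalence, we may assume that there is a simplicial $G$-map $P\to\Sigma$ sending $Y$ to a vertex $o$. The preimage $P_\sigma$ of a closed simplex is a cocompact $N$-complex.

Working $G$-equivariantly by induction on $\dim\sigma$, enlarge $P_\sigma\cup\bigcup_{\tau<\sigma}Y_\tau$ to a cocompact $(m-1)$-connected $N$-complex $Y_\sigma$. After adding finitely many orbits of $(m+1)$-cells, the $m$-skeleton of $Y_\sigma$ can be homotoped into each $Y_\tau$, and that of $Y_o$ into $Y$. All these inclusions are then $m$-connected. The union $P'$ of the $Y_\sigma$ is their homotopy colimit over $\Sigma$. It is therefore $(m-1)$-connected, and $\pi_m(P')$ is generated by the images of the $\pi_m(Y_\sigma)$, all of which coincide with the image of $\pi_m(Y)$. This proves (2).

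For one $\sigma$ in each $L$-orbit, choose an $N$-map $r_\sigma\colon Y_\sigma^{(m)}\to Y$. For $\ell\in L$, choose a word $w$ representing it, let $g\in G$ be the corresponding product of lifts, and put $r_{\ell\sigma}=f_wr_\sigma g^{-1}$. Let $M=L\cdot D$ with $D$ large. Since $L$ is finitely presented, $f_w$ modulo $M$ depends only on $\ell$. There are finitely many orbits of cells, and of pairs $\tau<\sigma$. So we may also arrange that $r_\sigma$ takes all attaching maps of $(m+1)$-cells into $M$, and that $r_\sigma\equiv r_\tau\bmod M$ on $Y_\tau^{(m)}$.

Attach cells to each $Y_\sigma$ along $r_\sigma^{-1}M$. The inclusions now induce bijections on $\pi_j$ for $j\leq m$, so the $m$th Postnikov sections form a diagram of weak equivalences. By the lemma underlying Quillen's Theorem B \cite{Qu}, each is the homotopy fibre over $\Sigma$ of the homotopy colimit. As $\pi_{m+1}(\Sigma)=0$, a sphere of $Y_o$ that dies in $P'$ lies in $r_o^{-1}M$. For large $D$ we have $r_o|_Y\equiv\mathrm{id}\bmod D$, and (1) follows.
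\end{proof}

We need two variations on Brown's finiteness criterion \cite{Br}.

\begin{lemma}\label{glue}
Let $Q$ be an $N$-space built by attaching finitely many pieces $N\times_{N_a}(Q_a\times\mathbb B^{d_a})$ along $N\times_{N_a}(Q_a\times\partial\mathbb B^{d_a})$, where $\mathbb B^d$ is the $d$-ball. Suppose that each $N_a$ is of type $\mathrm F_m$ and that there is an $m$-connected map $Y_{N_a}\to Q_a$, with kernel $M_a$. Then $Q\times EN$ maps to $\overline{Y[M]}$, where
\[
M=D+\sum_{d_a=0}iM_a
\]
for some $D$. The kernel of any map $Y\to Q$ lies in a submodule of this form.
\end{lemma}

\begin{proof}
Up to homotopy, $Q_a\times EN$ is obtained from $Y_{N_a}$ by attaching $(m+1)$-cells along members of $M_a$, and then higher cells. So $Q\times EN$ is equivalent to a complex whose $(m+1)$-skeleton is cocompact, apart from these $(m+1)$-cells for $d_a=0$. Map its $m$-skeleton to $Y$, extending the maps $i$, and put the finitely many other attaching maps into $D$. For the last claim, enlarge $D$ so that the composite $Y\to\overline{Y[M]}$ is homotopic to the inclusion.
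\end{proof}

\begin{lemma}\label{action}
Let $G$ act without rotations on an $m$-connected simplicial complex $\cW$, with all stabilisers $N_\sigma$ of type $\mathrm F_m$.
\begin{enumerate}
\item If $N$ acts cocompactly, then $Z(N)=D+\sum iZ(N_w)$ for finitely many vertices $w$.
\item Suppose that $G/N=\langle t\rangle$ and that $G_\sigma N=G$ for all $\sigma$. Then every $t$-small submodule lies in a finite sum $D+\sum iM_w$, where $w$ is a vertex and $M_w\subset Z(N_w)$ is $t$-small.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Lemma~\ref{glue} to $\cW$, with each $Q_a$ a point.

In (2), the given submodule dies in a cocompact $G$-complex $P$ of dimension at most $m+1$. We may assume that $P$ maps simplicially to the barycentric subdivision of $\cW$. Let $P_w$ be the preimage of the closed star of $w$, and put $P_\sigma=\bigcap_{w\in\sigma}P_w$. This is a cocompact $G_\sigma$-complex. It is non-empty for only finitely many $G$-orbits of $\sigma$, and these are also $N$-orbits.

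By descending induction on $\dim\sigma$ and Lemma~\ref{top}, enlarge the non-empty $P_\sigma$ equivariantly to cocompact $G_\sigma$-complexes $Q_\sigma$. We require that $Q_\sigma\supset Q_\tau$ for $\sigma\subset\tau$, and that there is an $m$-connected map $Y_{N_\sigma}\to Q_\sigma$; its kernel is $t$-small. Now $P\simeq\bigcup P_\sigma\times\sigma$ maps to $\bigcup Q_\sigma\times\sigma$, to which Lemma~\ref{glue} applies.
\end{proof}

\textbf{Distortion.}
The last lemma of this section turns relative smallness into smallness.

\begin{lemma}\label{dist}
Let $U\leq G/N$ be an abelian group generated by finitely many commutators of elements that centralise $U$. Suppose that
\begin{itemize}
\item[$(*)$] there is a $U$-small $M$ such that every submodule containing $M$ is invariant under $f_s$ for all generators $s$ of $U$.
\end{itemize}
Then every $U$-small submodule is small.
\end{lemma}

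Since $M$ may be enlarged, $(*)$ is independent of choices, and it passes to any subgroup $U'\leq U$ with $U\preceq U'$.

\begin{proof}
Let $u_1,\dots,u_d$ be the given commutators. Take $M=U\cdot D_0$, where the $f_{u_j}^{\pm1}$ commute and cancel modulo $D_0$. Put $B_c=\sum_{|w|\leq c}f_wD_0$. For finitely generated $I$, let $\nu(I)$ be the least $c$ for which some finitely generated $I'\supset I$ satisfies
\[
f_sI'\subset I'+B_c\quad\text{for all }s=u_j^{\pm1}.
\]
This is finite by $(*)$, and $\nu(I+J)=\max(\nu(I),\nu(J))$.

Let $g$ centralise $U$. Choose $D\supset f_gD_0$ with $f_sf_g\equiv f_gf_s\bmod D$, and choose $c_g$ with $f_sD\subset D+B_{c_g}$, for all $s$. Then
\[
f_gB_c\subset\sum_{|w|\leq c}f_wD\subset D+B_{c+c_g}.
\]
Using $f_gI'+D$ in the definition of $\nu$, we get $\nu(f_gI)\leq\nu(I)+c_g$.

Now let $u=[a,b]$ be one of the $u_j^{\pm1}$, and let $0\leq j\leq k^2$. Write $j=kl+l'$ with $0\leq l'<k$. The word $u^j$ can be rewritten from left to right as $[a^k,b^l]u^{l'}$, by repeating the moves
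\[
a^kb^la^{-k}b^{-l}u^k\ \longrightarrow\ a^kb^l(a^{-1}u)^kb^{-l}\ \longrightarrow\ a^kb^{l+1}a^{-k}b^{-l-1}.
\]
These use a fixed finite set of relations, each applied after a prefix of length $O(k)$. So the two words give congruent maps modulo $\sum_{|w|=O(k)}f_wD$, where $D$ is fixed and $w$ is a word in $a,b,u$. It follows that $\nu(f_u^jI)\leq\nu(I)+O(k)$, uniformly in $I$.

By induction on $c$, the submodule $B_c$ is the sum of the $f_{u_1}^{j_1}\cdots f_{u_d}^{j_d}D_0$ with $\sum|j_l|\leq c$. Hence $\nu(B_c)=O(\sqrt c)$, and $\nu(B_c)\leq c$ for large $c$. The corresponding $I'\supset B_c$ is finitely generated and invariant, so $M$ is small. Finally, $U\cdot D\subset D+M$ for every $D$, by $(*)$.
\end{proof}

\section{Two complexes and the proof of Theorem A}

Put $q=2m+3$. The \emph{coset complex} of a family of subgroups has their left cosets as vertices. A set of cosets spans a simplex when they have a common element.

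A \emph{$\pi$-basis} is the image of $X$ under an element of $G_n$, and a \emph{factor} is a subgroup generated by part of a $\pi$-basis. A factor $A$ has its own groups $G(A)$ and $K(A)$. Let $\cQ(A)$ be the complex whose vertices are the corank one factors of $A$. A set of vertices spans a simplex if they arise by omitting single elements from one $\pi$-basis of $A$.

An automorphism of $F_n$ preserving $F_{[n]\setminus j}$ sends $x_j$ to $ax_j^{\pm1}b$ with $a,b\in F_{[n]\setminus j}$. It follows that $\cQ(F_n)$ is the coset complex of the groups $G([n]\setminus j,\{j\})$, and that simplex stabilisers are conjugate to the groups $G([n]\setminus T,T)$.

\begin{theorem}\label{Q}
For $n\geq1$, the complex $\cQ(F_n)$ is contractible.
\end{theorem}

Let $[n]=R\sqcup T$. Call $t=t_{v,\phi}$ \emph{admissible} if $v\in H_R$, if $|\supp v|\geq q$, and if either $\phi(H_R)=0$ or $\supp\phi$ contains $q$ elements of $R\setminus\supp v$. Let $J\subset R$ be a set of $q$ indices outside both supports. In the coset complex of the subgroups $G(R\setminus b,T)\leq G(R,T)$ for $b\in J$, let $\cW_t$ be the full subcomplex on the vertices $gG(R\setminus b,T)$ with
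\[
v\in gH_{R\setminus b}\quad\text{and}\quad\phi(ge_b)=0.
\]

\begin{theorem}\label{W}
If $t$ is admissible, then $\cW_t$ is $m$-connected.
\end{theorem}

Both theorems are proved in Section 4. The next one is proved in Section 5. Write $\Gamma=\Gamma_n[2]\cap\SL(n,\Z)$.

\begin{theorem}\label{arith}
Let $n\geq4$ and suppose that $K_n$ is of type $\mathrm F_m$. Let $U\leq\Gamma$ be an abelian group generated by finitely many transvections. Suppose that whenever $M\subset Z(K_n)$ is $U$-small, so are $f_\gamma M$ for every $\gamma\in\Gamma$ and $t\cdot M$ for every transvection $t\in\Gamma$. Then $Z(K_n)$ is $U$-small.
\end{theorem}

For the rest of this section we write $\rho=\rho_m\geq q$ and assume the following hypothesis, which is vacuous for $m=0$:
\begin{equation}\tag{$\mathrm H_m$}
K(R,T)\text{ is of type }\mathrm F_m\text{ whenever }|R|\geq\rho_m,\text{ for }T\text{ of any size.}
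\end{equation}

\begin{prop}\label{peel}
Let $t=t_{v,\phi}$ be admissible. Let $I\subset R$ contain $\supp v$ and $R\cap\supp\phi$, with $|I|\geq\rho$. Then every $t$-small submodule of $Z(K(R,T))$ lies in the sum of a small submodule and finitely many \emph{pieces} of the following kind.

After a change of basis by an element of $G(R,T)$, which depends on the piece, there is a partition $R=B\sqcup C$ with
\[
I\subset C,\qquad|C\setminus I|<q,\qquad v\in H_C,\qquad\phi(H_B)=0,
\]
and the piece is the image of a $t$-small submodule of $Z(K(C,T))$.
\end{prop}

\begin{proof}
If $|R\setminus I|<q$, take $C=R$. Otherwise choose $J\subset R\setminus I$, and let the preimage of $\langle t\rangle$ in $G(R,T)$ act on $\cW_t$. For a simplex $gG(R\setminus J',T)$, the matrix $g^{-1}tg$ lies in the image of $G(R\setminus J',T)$, so $t$ lifts to the stabiliser. The stabiliser in $K(R,T)$ is of type $\mathrm F_m$ by $(\mathrm H_m)$. Apply Lemma~\ref{action}(2) and induct on $|R|$.
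\end{proof}

\textbf{A Birman exact sequence.}
The projection $K(R,T)\to K(R)$ has kernel $[F_R,F_R]^T$, which is not finitely generated. Nevertheless it behaves like a map whose kernel has finite type.

\begin{prop}\label{birman}
Let $|R|\geq\rho+2q$, and let $p$ be induced by $K(R,T)\to K(R)$. Then $p^{-1}$ takes small submodules to small submodules.
\end{prop}

\begin{proof}
We may assume that $[n]=R\sqcup T$. It suffices to treat the map $p$ from $N=K(R,T)$ to $K=K(R,T\setminus z)$, for one $z\in T$. Let $U=\{t_{h,e_z^*}:h\in H_R\}$. Its preimage in $G(R,T)$ is $G=F_R\rtimes K$.

The group $G$ acts cocompactly on $Y_K[D]$ with cell stabilisers $F_R$. So $Y_K[D]\times EG$ is equivalent to a cocompact $G$-complex, and $p^{-1}D$ is $U$-small by Lemma~\ref{top}. We must therefore show that $U$-small submodules are small. For large $D$ we have $pf_s\equiv p\bmod D$ for all generators $s$ of $U$. By \eqref{lattice}, condition $(*)$ holds with $M=p^{-1}D$.

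Let $\chi=\sum_{j\in R}e_j^*$, and let $U'\leq U$ be given by $\chi(h)=0$. We claim that $U\preceq U'$. This will finish the proof. Indeed, for $h\in H_R\cap\ker\chi$ and $j\in R$, the elements $t_{h,\chi}$ and $t_{e_j,e_z^*}$ centralise $U'$. By \eqref{comm} their commutators generate a finite index subgroup of $U'$, to which Lemma~\ref{dist} applies.

Let $v$ be a sum of $q$ distinct basis vectors of $H_R$, and put $t=t_{v,e_z^*}$. By Lemma~\ref{formal}, $M\subset U'\cdot M'$ for some $t$-small $M'$. Apply Proposition~\ref{peel} to $M'$ with $|I|=\rho$, and consider one piece in its own basis. Since $|B|\geq q+1=2(m+2)$, we can choose $m+2$ disjoint pairs $\{b_j,b_j'\}$ in $B$. Put $y_j=s_{b_j}s_{b_j'}=x_{b_j}x_{b_j'}^{-1}$. As $\chi(x_{b_j'})$ is odd, we may assume that $\chi(y_j)\neq0$, by inverting $x_{b_j'}$ if necessary.

Let $N'\leq K(C,T\cup B)\leq N$ consist of the elements that conjugate the two members of the $j$th pair by the same element $w_j\in[F_C,F_C]$, for each $j$, and fix the generators with unpaired indices in $B$. Let $\Delta_j\leq N'$ be the subgroup in which $s_z$ is also conjugated by $w_j$. The coset complex of the $\Delta_j$ is a join of $m+2$ copies of $[F_C,F_C]$, so it is $m$-connected. The group $N'$ and all intersections of the $\Delta_j$ have the form $[F_C,F_C]^k\rtimes K(C)$, and so are of type $\mathrm F_m$. Lemma~\ref{action}(1) gives $Z(N')=D+\sum_jiZ(\Delta_j)$.

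The automorphism conjugating $s_z$ by $y_j$ and fixing the other generators centralises $\Delta_j$, and its image lies in $U\setminus U'$. Since $K(C,T)\leq N'$, summing over the pieces gives
\[
M\subset M_1:=U'\cdot\Big(D+\sum_aiZ(\Delta_a)\Big)
\]
for all large $D$. Here the sum is finite, and each $\Delta_a$ is centralised by a lift of some $\beta_a\in U\setminus U'$.

Choose $\tau\in U\setminus U'$ lying in every $U'\langle\beta_a\rangle$. On $\Delta_a$, conjugation by a suitable lift of $\tau^{\pm1}$ agrees with conjugation by a lift of an element of $U'$. So for large $D$,
\[
f_\tau^{\pm1}iQ\subset U'\cdot iQ+D\quad\text{for all submodules }Q\subset Z(\Delta_a).
\]
Take $D$ large enough also for Lemma~\ref{formal}(1), applied to $f_\tau^{\pm1}$ and $U'$. By $(*)$, we may assume that $M_1$ is invariant under $f_\tau^{\pm1}$. Hence there are finitely generated $Q_a\subset Z(\Delta_a)$ with
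\[
f_\tau^{\pm1}D\subset M_2:=U'\cdot\Big(D+\sum_aiQ_a\Big).
\]
These inclusions show that $M_2$ is invariant under $f_\tau^{\pm1}$. It is $U'$-small and contains the arbitrarily large $D$. So $\langle U',\tau\rangle\preceq U'$, and the claim follows from Lemma~\ref{formal}(3).
\end{proof}

\begin{corollary}\label{cyclic}
Let $|R|\geq\rho+2q$. Let $K(R,T)\leq S\leq G(R,T)$, with $S/K(R,T)=\langle t\rangle$. Write $\bar S$ and $\bar t$ for the restrictions to $F_R$ and $H_R$.
\begin{enumerate}
\item The preimage under $p$ of a $\bar t$-small submodule is $t$-small.
\item Every $S$-map from $Y_S$ to a cocompact $\bar S$-complex has small kernel.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Take $D$ with $pf_t^{\pm1}\equiv f_{\bar t}^{\pm1}p\bmod D$. Then $p(t\cdot iD)$ contains $D$ and is invariant under $f_{\bar t}^{\pm1}$. By \eqref{lattice}, $p^{-1}(\bar t\cdot D)\subset t\cdot iD+\ker p$, and $\ker p$ is small.

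(2) Let $P$ be the target. Enlarging $P$ only enlarges the kernel. By Lemma~\ref{top}, choose a cocompact $P'\supset Y_S$ with an $m$-connected map $Y_{K(R,T)}\to P'$. Enlarge $P$ so that the given map extends over $P'$, and so that $Y_{K(R,T)}\to P$ factors through $p$ up to homotopy. The kernel of this last map is $t$-small, by Lemma~\ref{top} and (1). It therefore dies in a cocompact $S$-complex $P''\supset P'$. Every $m$-sphere of $P'$ comes from $Y_{K(R,T)}$, so the kernel of $Y_S\to P$ also dies in $P''$, and is small.
\end{proof}

\textbf{Changing the direction of a transvection.}
Regard a simplex $\sigma$ of $\cQ(A)$ as a \emph{step} $A'\to A$, where $A'$ is the intersection of its vertices. A \emph{route} is a sequence of consecutive steps. A step adjoins $|\sigma|$ basis elements to $A'$ at once. Adjoining them in batches subdivides it into a route, and its subdivisions form the face poset of a permutohedron $\Pi_\sigma$, a ball of dimension $|\sigma|-1$. The routes from $A'$ to $A$ are thus the cells of a regular CW complex $\cR(A',A)$, each cell being a product of permutohedra.

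\begin{lemma}\label{routes}
The complex $\cR(1,A)$ is contractible.
\end{lemma}

\begin{proof}
Induct on the rank, starting from the point $\cR(1,1)$. Taking the last step is a poset map to the face poset of $\cQ(A)$. Consider the routes whose last step contains $\sigma\colon A'\to A$. Splitting off $\sigma$ deformation retracts this poset onto the routes whose last step is $\sigma$, which form a copy of $\cR(1,A')$. Now apply Quillen's Theorem A \cite{Qu} and Theorem~\ref{Q}.
\end{proof}

\begin{prop}\label{row}
Let $[n]=B\sqcup C$ with $|B|\geq\rho+2q$. Let $t=t_{v,\phi}$ with $v\in H_C$ and $\phi(H_B)=0$, and let $t'=t_{v+x,\phi}$ with $x\in H_B$. If $M\subset Z(K(C))$ is $t$-small, then $iM\subset Z(K_n)$ is $t'$-small.
\end{prop}

\begin{proof}
Let $G'\leq G_n$ be the preimage of $\langle t'\rangle$. The submodule $M$ dies in a cocompact complex $P$ for the preimage of $\langle t\rangle$ in $G(C)$. By Lemma~\ref{routes}, $P$ maps into a subcomplex of $\cR(1,F_C)$ with finitely many orbits of cells. Taking free products with $F_B$ maps this subcomplex to $\cR(F_B,F_n)$.

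Call a step \emph{allowed} if it is a $G'$-translate of a step occurring in this image. Let $\cR_0(A',A)$ be the subcomplex of routes made of allowed steps. We have a $K(C)$-map $P\to\cR_0(F_B,F_n)$. For a factor $A$, let $G_A\leq G(A)$ be the image of its stabiliser in $G'$. It contains $K(A)$, with cyclic quotient. We need two observations.

\emph{(a) There are finitely many $G'$-orbits of allowed steps.} Let $\sigma\colon A'\to A$ be any step, and suppose that $y\in H_1(A')$. Then $t_{y,\phi}$ has a lift fixing $\sigma$: in a $\pi$-basis adapted to $\sigma$ with $A'=F_R$, choose a lift in $G(R,[n]\setminus R)$. Taking $y=x$ shows that, for a step in our image, the $t$-translates and the $t'$-translates lie in the same $K_n$-orbits.

\emph{(b) The stabiliser $S\leq G_A$ of a step $\sigma\colon A'\to A$ maps onto $G_{A'}$.} The image contains $K(A')$. If $G_{A'}\neq K(A')$, then a power of $t'$ preserves $H_1(A')$ and acts non-trivially on it. This forces $v+x\in H_1(A')$, so $t'$ has a lift fixing $\sigma$, as in (a).

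For each endpoint $A$ of an allowed step we construct a $G_A$-space $\cE(A)$, together with $G'$-equivariant maps
\[
\cE(A')\times\cR_0(A',A)\to\cE(A)
\]
that are compatible with concatenation of routes. We require a $G_A$-map $\overline{P_A}\to\cE(A)$ that is a weak equivalence, where $P_A$ is a cocompact $G_A$-complex receiving an $m$-connected map from $Y_{K(A)}$.

Induct on the rank of $A$, treating one factor in each $G'$-orbit. Let $Q$ be the union of the spaces $\cE(A')\times\cR_0(A',A)$ for $A'\neq A$, glued using the maps already defined. It may be empty. It is built by attaching $\cE(A')\times\Pi_\sigma$ along $\cE(A')\times\partial\Pi_\sigma$ for each allowed step $\sigma\colon A'\to A$, in order of increasing $|\sigma|$. By (a), these steps form finitely many $G_A$-orbits.

The stabiliser $S$ of such a step contains a copy of $K(A')$. Choosing $Y_S\supset Y_{K(A')}$ gives an $m$-connected map $Y_S\to P_{A'}\to\cE(A')$. Since $A'$ has rank at least $|B|$, its kernel is small by (b) and Corollary~\ref{cyclic}(2). Lemmas~\ref{glue} and~\ref{top}(2) now give a map $Q\times EG_A\to\overline{P_A}$, with $P_A$ as required. Let $\cE(A)$ be the double mapping cylinder of
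\[
Q\longleftarrow Q\times EG_A\longrightarrow\overline{P_A}.
\]
It contains $Q$, which supplies the required maps. This completes the construction.

The group $K(C)$ fixes $F_B$ pointwise, so it acts trivially on $\cE(F_B)$. Choosing a point there gives a $K(C)$-map $P\to\cR_0(F_B,F_n)\to\cE(F_n)$, which lifts up to homotopy to $\overline{P_{F_n}}$. Since $G_{F_n}=G'$, the submodule $M$ dies in a cocompact $G'$-complex. After enlarging this complex, $iM$ dies under a map from $Y_{K_n}$. Lemma~\ref{top} finishes the proof.
\end{proof}

\textbf{A family of abelian subgroups.}
Put $d=\rho+3q-1$, and let $n\geq(2q+3)d=\rho_{m+1}$. Call $V\leq H$ \emph{spread} if it has a basis $v_1,\dots,v_d$ whose supports are disjoint and of size $q+1$. Let $\supp V$ be their union. Let $U_V$ be the abelian group generated by the $t_{v,\phi}$ with $v\in V$ and $\phi\in V^\perp$. From now on $\preceq$ refers to $Z(K_n)$.

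We use the following fact. If a direct summand of $H$ or $H^*$ meets a residue class mod 2, then its elements in that class span it rationally.

\begin{lemma}\label{spread}
Let $V$ and $V'$ be spread, with disjoint supports. Let $U'$ be generated by the $t_{v,\phi}$ with $v\in V$ and $\phi\in(V+V')^\perp$. Then $U_V\preceq U'\preceq U_{V'}$.
\end{lemma}

\begin{proof}
At least $d$ indices lie outside $\supp V\cup\supp V'$. Fix a set $J_0$ of $q$ of them. The $2d$ basis vectors are independent mod 2, so $(V+V')^\perp$ contains a covector with support $J_0$. Consider $t=t_{v,\phi}$, where $v$ is a basis vector of $V$, and $\phi\in V^\perp$ has support $J_0$. These elements generate a finite index subgroup of $U_V$. Those with $\phi(V')=0$ generate a finite index subgroup of $U'$, and $U'$ normalises $U_{V'}$. By Lemma~\ref{formal}(3), it suffices to show that $t\preceq U'$, and that $t\preceq U_{V'}$ if $\phi(V')=0$.

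Enlarge $\supp v\cup J_0$ to a set $I$ of size $\rho+2q$, using indices outside $\supp V\cup\supp V'$. Apply Proposition~\ref{peel} with $T=\emptyset$. Consider one piece $iM$, with $M\subset Z(K(C))$, in its own basis. We have $\rho+2q\leq|C|\leq d$ and $|B|\geq\rho+2q$. As $|C\setminus I|<q$, the support of each basis vector of $V+V'$ other than $v$ meets $B$. So these vectors have linearly independent projections to $H_B$.

Consequently there are $j\geq1$ and $\phi'\in(V+V')^\perp$ with $\phi'=j\phi$ on $H_C$. The element $t_{v,\phi'}\in U'$ lifts to $G(C,B)$ and restricts to $t^j$ on $H_C$. By Corollary~\ref{cyclic}(1), $iM$ is $t_{v,\phi'}$-small. This proves $t\preceq U'$.

Now suppose that $\phi(V')=0$. Write $y=y_B+y_C$ for $y\in V'$. The map $y\mapsto y_B$ has rank $d\geq|C|$. So there is a homomorphism $\lambda\colon H_B\to H_C\cap\ker\phi$ such that
\[
V'\to H_C\cap\ker\phi,\qquad y\mapsto y_C-2\lambda(y_B)
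\]
is rationally onto: make $y\mapsto\lambda(y_B)$ rationally onto, and multiply $\lambda$ by a large integer. Hence some $y\in V'$ has the form $jv+x$, with $j\geq1$ and $x=y_B+2\lambda(y_B)$.

Choose $g\in G(C,B)$ fixing $F_C$ pointwise and acting on $H_B$ by $1+2\lambda$. The inclusion of $K(C)$ and its conjugate by $g$ are both sections of $K(C,B)\to K(C)$. Let $i'$ be induced by the second. By \eqref{lattice} and Proposition~\ref{birman}, $iM\subset i'M+D$ for some $D$. We have $x\in gH_B$ and $\phi(gH_B)=0$. So Proposition~\ref{row}, applied to $t^j$ after the change of basis $g$, shows that $i'M$ is $t_{y,\phi}$-small. Finally, $t_{y,\phi}\in U_{V'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
It suffices to deduce $(\mathrm H_{m+1})$ from $(\mathrm H_m)$. Let $n\geq\rho_{m+1}$. Since $n>2d(q+1)$, any two subsets of $[n]$ of size $d(q+1)$ are joined by a chain of such subsets in which consecutive terms are disjoint. By Lemma~\ref{spread}, the class of $U_V$-small submodules is the same for all spread $V$. We check the hypotheses of Theorem~\ref{arith} for this class.

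It is preserved by each $f_\gamma$, since $\gamma U_V\gamma^{-1}=U_{\gamma V}$. Now let $t=t_{u,\phi}$ be any transvection in $\Gamma$, with $\phi$ primitive. Choose $d$ disjoint sets of the even size $q+1$, each contained in or disjoint from $\supp\phi$. They are the supports of a basis $v_1,\dots,v_d$ of some spread $V\leq\ker\phi$.

Every $v\in\ker\phi$ congruent to $v_1$ mod 2 also lies in a spread subgroup of $\ker\phi$, so $t_{v,\phi}\preceq U_V$. These elements generate a finite index subgroup of $\{t_{v,\phi}:v\in\ker\phi\}$, which is abelian and normalises $U_V$. By Lemma~\ref{formal}(3), $\langle U_V,t\rangle\preceq U_V$. This is the second hypothesis.

Thus $Z(K_n)$ is $U_V$-small. It is therefore $U'$-small, with $V'$ and $U'$ as in Lemma~\ref{spread}, and $(*)$ holds for $U'$ with $M=Z(K_n)$. Choose $u\in V'$ and $\psi\in V^\perp$ with $\psi(u)\neq0$. For each generator $t_{v,\phi}$ of $U'$, the elements $t_{v,\psi}$ and $t_{u,\phi}$ centralise $U'$. By \eqref{comm}, Lemma~\ref{dist} applies to a finite index subgroup of $U'$. Hence $Z(K_n)$ is small, and $K_n$ is of type $\mathrm F_{m+1}$.

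By Proposition~\ref{birman}, the same holds for $K(R,T)$ whenever $|R|=n$. This is $(\mathrm H_{m+1})$.
\end{proof}

\section{The connectivity of the complexes}

\textbf{McCullough--Miller space.}
A \emph{hypertree} $\tau$ on $\{0,\dots,n\}$ is a family of subsets of size at least two, called edges, whose vertex--edge incidence graph is a tree. Deleting a vertex $j$ partitions the other vertices into \emph{branches} at $j$. If there is only one branch, $j$ is a \emph{leaf}. The hypertrees $\tau'\leq\tau$ are those obtained by merging branches, independently at each vertex.

For each branch at $j$ not containing $0$, consider the automorphism conjugating the $s_i$ in that branch by $s_j$. These form a basis of an elementary abelian 2-group $G_\tau\leq G_n$. Let $\cX$ be the poset of pairs $(\tau,gG_\tau)$ with $g\in G_n$, ordered by $\leq$ and inclusion. It has dimension $n-1$.

McCullough--Miller \cite{MM} proved that \emph{$\cX$ is contractible}; see \cite{Pi} for the description by hypertrees. (These sources work with $G_n/\langle s_0\rangle\leq\mathrm{Out}(W)$, which gives the same poset.) As $G_n$ acts cocompactly with finite stabilisers, it is of type $\mathrm F_\infty$.

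For $T\subset[n]$, let $\cX^T$ be the downward closed subposet of pairs in which every $j\in T$ is a leaf and $g\in G([n]\setminus T,T)$. This is a retract of $\cX$, and so is contractible. Indeed, deleting the letters $s_j$ with $j\in T$ from all conjugating words defines a retraction $G_n\to G([n]\setminus T,T)$. It takes $G_\tau$ into $G_{\tau'}$, where $\tau'$ is obtained by merging all branches at each $j\in T$.

\begin{lemma}\label{leaves}
For non-empty $J\subset R$, the coset complex of the subgroups $G(R\setminus j,T\cup j)\leq G(R,T)$, for $j\in J$, is $(|J|-2)$-connected. It is contractible if $J=R$ and $T=\emptyset$.
\end{lemma}

\begin{proof}
Assume that $[n]=R\sqcup T$. Let $\cX'\subset\cX^T$ consist of the pairs in which some $j\in J$ is a leaf. It is covered by the translates of the $\cX^{T\cup j}$. Non-empty intersections of these are translates of the contractible posets $\cX^{T\cup J'}$, and the nerve is the coset complex. So that complex is equivalent to $\cX'$.

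The elements below a given pair form a product of posets, one for each vertex. Its lower link is thus a join of non-empty complexes, one for each vertex that is not a leaf. For a pair outside $\cX'$, the lower link is therefore $(|J|-2)$-connected. Hence $(\cX^T,\cX')$ is $(|J|-1)$-connected, which proves the first claim. Every hypertree has a leaf other than $0$, so in the second case $\cX'=\cX$.
\end{proof}

The second claim is Theorem~\ref{Q}.

\begin{lemma}\label{blocks}
Let $B_1,\dots,B_k\subset R$ be disjoint and non-empty. The coset complex of the subgroups $G(R\setminus B_j,T)\leq G(R,T)$ is $(\lceil k/2\rceil-2)$-connected.
\end{lemma}

\begin{proof}
A family of $k$ subgroups gives a $k$-cube consisting of the classifying spaces of their intersections. The coset complex is the homotopy fibre of the map from the homotopy colimit of the punctured cube to the last term. So it is $(c-1)$-connected exactly when that map is $c$-connected, that is, when the cube is \emph{$c$-cocartesian}. A map between two $c$-cocartesian cubes is a $c$-cocartesian cube, and so is a composite of two $c$-cocartesian cubes in one direction \cite[Section 1]{Go}.

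An index $b$ can be added to $R'$ in two stages,
\[
G(R',T')\leq G(R',T'\cup b)\leq G(R'\cup b,T').
\]
Our cube is thus an iterated composite of cubes in which each direction is a single stage. In such a cube, at least $l=\lceil k/2\rceil$ directions are stages of the same kind. It suffices to show that all faces in these $l$ directions are $(l-1)$-cocartesian. For the first kind of stage, the coset complex is a join of $l$ copies of some $W_{R'}$. For the second kind, use Lemma~\ref{leaves}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{W}]
We adapt a retraction argument of Putman \cite{Pu}. Choose disjoint blocks $B_b=\{a,a',b\}\subset R$, one for each $b\in J$, with $a\in\supp v$ and $a'\in\supp\phi\setminus\supp v$. Omit $a'$ if $\phi(H_R)=0$. Let $\mathcal B$ be the coset complex of the groups $G(R\setminus B_b,T)$. It is $m$-connected by Lemma~\ref{blocks}.

Form a complex $\cW'$ on the vertices of $\mathcal B$ and $\cW_t$. Its simplices are the sets of cosets with a common element, having at most one coset for each $b\in J$. Let $\sigma$ be a simplex of $\cW_t$ with $k$ vertices. The part $\mathcal B_\sigma$ of its link lying in $\mathcal B$ is a complex as in Lemma~\ref{blocks}, with $q-k$ blocks. It is therefore $(m-k)$-connected. We obtain $\cW'$ from $\mathcal B$ by attaching the contractible joins $\sigma*\mathcal B_\sigma$ along the $(m-1)$-connected complexes $\partial\sigma*\mathcal B_\sigma$. So $\cW'$ is $m$-connected.

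It remains to retract $\cW'$ onto $\cW_t$. By the Euclidean algorithm with even quotients \cite[Section 2]{Fu}, a level 2 matrix carries any vector with exactly one odd coordinate to a multiple of that coordinate vector. Given a vertex $gG(R\setminus B_b,T)$, apply this to the $B_b$-coordinates of $g^{-1}v$. Then, if $a'$ is present, apply it to the $\{a',b\}$-coordinates of $\phi$ in the new basis. We obtain $h\in G(B_b)$ such that $ghG(R\setminus b,T)$ is a vertex of $\cW_t$. This vertex does not depend on the representative $g$, because $G(R\setminus B_b,T)$ commutes with $h$ and lies in $G(R\setminus b,T)$.

Choose one such $h$ for each vertex of $\mathcal B$. If $g$ is a common element of the cosets in a simplex of $\cW'$, and $h_1,\dots,h_l$ are the elements chosen for its vertices in $\mathcal B$, then $gh_1\cdots h_l$ is a common element of the image cosets. So we have a simplicial retraction.
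\end{proof}

\section{From transvections to the congruence subgroup}

We use two theorems. Carter--Keller \cite{CK} proved that, for fixed $n\geq3$, every element of $\SL(n,\Z)$ is a product of boundedly many powers of elementary matrices $E_{ij}$. Van der Kallen \cite{vdK} proved that, for $n\geq4$ and any commutative ring $\Lambda$, the kernel of the map from the Steinberg group $\mathrm{St}(n,\Lambda)$ to $\SL(n,\Lambda)$ is central.

In this section, words are in the letters $E_{ij}^{\pm1}$, and a \emph{syllable} is a power of a letter. Our \emph{relators} are the words $ss^{-1}$ and the Steinberg commutator relators with entries $\pm1$. They form a finite set. Write $w\sim_\ell w'$ if one can pass from $w$ to $w'$ by inserting and deleting relators, each time after a prefix with at most $\ell$ syllables.

\begin{lemma}\label{central}
For each $k$ there is a $c$ with the following property. If $z$ has at most $k$ syllables and represents $1\in\SL(n,\Z)$, then $yz\sim_czy$ for every syllable $y$.
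\end{lemma}

\begin{proof}
Each Steinberg relation with arbitrary integer entries follows from our relators through words with a bounded number of syllables. For instance, move the letters of $E_{jl}^b$ one at a time through $E_{ij}^a$, collecting each new letter $E_{il}^{\pm1}$ into a single syllable.

Suppose that the lemma fails. Take a sequence of counterexamples with $c\to\infty$, all having the same pattern of indices. Their exponents define words $y$ and $z$ over the ring $\Lambda=\Z^{\mathbb N}$, with $z$ trivial in $\SL(n,\Lambda)$. By van der Kallen's theorem, $yz=zy$ follows from finitely many Steinberg relations over $\Lambda$. Specialising this derivation to each coordinate gives a uniform $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{arith}]
Choose a word $\bar\alpha$ representing each coset $\alpha$ of $\Gamma$ in $\SL(n,\Z)$, taking the empty word for $\Gamma$ itself. For each letter $s$, let $f_{\alpha,s}$ be a map $f_\gamma$ with $\gamma=\bar\alpha\,s\,\overline{\alpha s}^{\,-1}\in\Gamma$. For a word $w$, let $f_w$ be the composite of these maps along $w$, starting from the trivial coset. If $w$ represents an element of $\Gamma$, then $f_{ww'}=f_wf_{w'}$. Put
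\[
N_\ell=\sum\{f_wD_0: w\text{ has at most }\ell\text{ syllables}\}.
\]
We choose $D_0$ so large that the composite along any relator, starting from any coset, is congruent to the identity modulo $D_0$. Then
\[
w\sim_\ell w'\quad\Longrightarrow\quad f_w\equiv f_{w'}\bmod N_\ell .
\]
Both $\Gamma$ and its preimage in $G_n$ are of type $\mathrm F_\infty$, so $Z(K_n)$ is $\Gamma$-small by Lemma~\ref{top}. We may therefore also assume that $Z(K_n)=\bigcup_\ell N_\ell$.

Each $N_\ell$ is $U$-small. Indeed, $f_{\alpha,s}f_{\alpha s,s}$ corresponds to the transvection $\bar\alpha s^2\bar\alpha^{-1}$. The map along a syllable is a power of one of these finitely many maps, possibly composed with one $f_{\alpha,s}$. So we can apply the hypothesis $\ell$ times.

Below, $c$ denotes various constants depending only on $n$, $U$ and the words $\bar\alpha$.

\emph{Claim. For each word $u$ there is a $D_u$ such that, for all $\ell$ and all words $w$ with at most $\ell$ syllables, $f_{wu}D_0\subset N_{\ell+c}+D_u$.}

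Let $u=a_1\cdots a_k$ in letters. By bounded generation, choose words $\omega_j$ with at most $c$ syllables representing $a_1\cdots a_j$, with $\omega_0$ empty. The words $z_j=\omega_{j-1}a_j\omega_j^{-1}$ represent the identity, so there is a $D_u$ with $f_{z_j}\equiv\mathrm{id}\bmod D_u$ for all $j$. By Lemma~\ref{central},
\[
w\,\omega_{j-1}a_j\ \sim_{\ell+c}\ w\,z_j\,\omega_j\ \sim_{\ell+c}\ z_j\,w\,\omega_j .
\]
Thus $f_{w\omega_{j-1}a_j}\equiv f_{w\omega_j}\bmod N_{\ell+c}+D_u$. This congruence persists when $a_{j+1}\cdots a_k$ is appended to both words. Hence $f_{wu}\equiv f_{w\omega_k}$ modulo the same submodule, and the claim follows.

Fix $k$, and split a word with $\ell+k$ syllables after the $\ell$th. Inserting a suitable $\bar\alpha^{-1}\bar\alpha$ there gives
\[
N_{\ell+k}\subset N_{\ell+c}+\sum_wf_wN_{k+c},
\]
where $w$ has at most $\ell+c$ syllables and represents an element of $\Gamma$.

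Represent the generators of $U$ by words $y_j=g_jE_{12}^{k_j}g_j^{-1}$. Since $N_{k+c}$ is $U$-small, Lemma~\ref{formal}(2) shows that it lies in $\sum_{y,u}f_{yu}D_0$. Here $y$ ranges over the ordered products $\prod y_j^{l_j}$, and $u$ ranges over a finite set depending on $k$. Cancelling from left to right gives $y\sim_cy'$, where $y'$ has at most $c$ syllables. Applying the claim to the words $wy'$, we obtain
\[
N_{\ell+k}\subset N_{\ell+c}+D\quad\text{for all }\ell.
\]
Here $D=\sum_uD_u$ depends on $k$ but not on $\ell$, and $c$ depends on neither. Take $k=c+1$. By induction on $\ell$ we get $Z(K_n)=N_c+D$, which is $U$-small.
\end{proof}

\section{The top homology of $\ptor_n$}

\begin{proof}[Proof of Theorem~\ref{B}]
The group $K_n\leq\mathrm{IA}_n$ is torsion-free, so it acts freely on $\cX$, which has dimension $n-1$. We show that every $(n-1)$-cycle $\zeta$ of $\cX/K_n$ with coefficients in $M$ is zero. Regard $\zeta$ as an equivariant chain on $\cX$, supported on finitely many orbits.

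The maximal elements of $\cX$ are the pairs $\xi=(\tau,gG_\tau)$ with $\tau$ a tree. Fix an injective homomorphism $\chi\colon H\to\mathbb R$, and define
\[
\mathrm{vol}(\xi)=\sum_{\{i,j\}\in\tau}|\chi(g(s_is_j))|.
\]
This is well defined, because $G_\tau$ conjugates each $s_is_j$ in the sum within $W$. It is also $K_n$-invariant. If $\zeta\neq0$, choose $\xi$ of largest volume in its support. The simplices containing $\xi$ define a non-zero reduced $(n-2)$-cycle $\zeta_\xi$ in the lower link of $\xi$.

A maximal element $\eta=(\tau',g'G_{\tau'})$ of this link arises by merging two edges $\{i,j\}$ and $\{i',j\}$. There are two such elements for each pair of adjacent edges. For one of them, $\chi(g'(s_is_j))$ and $\chi(g'(s_{i'}s_j))$ have the same sign, and for the other they have opposite signs.

Exactly two maximal elements other than $\xi$ lie above $\eta$. They replace one of the two edges by $\{i,i'\}$. If the signs are opposite, the new edge contributes the sum of the contributions of the two old ones, so both elements have larger volume than $\xi$. As $\partial\zeta=0$, the cycle $\zeta_\xi$ then vanishes on all simplices containing $\eta$. So $\zeta_\xi$ is supported on the union $\mathcal L$ of the cones $\cX_{\leq\eta}$ for which the signs agree.

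Conjugating a branch at $j$ changes the sign of one edge at $j$, and does not change relative signs at any other vertex. We can therefore choose $g$ in its coset so that, at each vertex, all edges have the same sign. Every $\eta$ with equal signs then has the form $(\tau',gG_{\tau'})$. Any intersection of the corresponding cones is the cone below $(\tau'',gG_{\tau''})$, where $\tau''$ is the meet of the $\tau'$. By the nerve theorem, $\mathcal L$ is contractible. Since $\dim\mathcal L\leq n-2$, we get $\zeta_\xi=0$, a contradiction.

Thus $H_j(K_n;M)=0$ for $j\geq n-1$. If $K_n$ were of type $\mathrm{FP}_{n-2}$, then $H_*(K_n;M)$ would be finitely generated for every $M$ that is finitely generated over $\Z$. So $K_n$ would be of finite homological type, contrary to \cite[Corollary 6.3]{JMM}.
\end{proof}

\end{document}
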